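\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Stochastic Lie Transport from Deterministic Fluid Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that Holm's three-dimensional stochastic Euler equations with Lie transport noise are a limit of the deterministic, unforced, compressible Euler equations. Randomness enters only through the initial data, which consist of a smooth vortical flow and a random narrow-band sound field. As the Mach number tends to zero, the velocity of the sound field becomes infinitely larger than that of the vortical flow. Nevertheless, the gas stays smooth on every compact subinterval of the lifespan of the stochastic equations, and its vorticity and particle paths converge with all their spatial derivatives. The noise is the fluctuating Stokes drift of the sound, and its correlation vector fields are given by a Green--Kubo formula. Every finite family of smooth divergence-free correlation fields with bounded derivatives is reached by a suitable sequence of sound fields. The proof combines a Lagrangian mean frame, local energy estimates for the coupled wave--vortex system, and an invariance principle.
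\end{abstract}

\section{Introduction}

In this paper we derive a stochastic fluid model from a deterministic one, with no forcing, dissipation or closure assumption. The stochastic model is the Euler equation with Lie transport noise introduced by Holm \cite{Holm}. For the vorticity 2-form $\omega$ on $\R^3$, identified with a divergence-free vector field, it reads
\begin{equation}\label{SALT}
d\omega+\pounds_{dx_t}\omega=0,\qquad
dx_t=u\,dt+\sum_{i=1}^K\xi_i(x)\circ dW_i(t),\qquad
u=\curl(-\Delta)^{-1}\omega .
\end{equation}
Here $\pounds$ is the Lie derivative, the $\xi_i$ are divergence-free, and the $W_i$ are independent Brownian motions, whose sign we have reversed relative to \cite{Holm}. Local well-posedness was first proved in \cite{CFH}. We take divergence-free data $\omega_0\in C_c^\infty(\R^3)$, with velocity $u_0$. We write $T^*\in(0,\infty]$ for the lifespan of the smooth, compactly supported solution, and $X_t$ for the stochastic flow of $dx_t$; see Section \ref{frame-sec}.

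Holm obtained \eqref{SALT} by imposing stochastic advection as a constraint in Hamilton's principle. He proposed that the noise stands for unresolved motion, and that the $\xi_i$ be taken from the correlations of that motion. This raises a basic question. Does a fluid obeying the ordinary deterministic equations ever behave according to \eqref{SALT}, and if it does, what are the $\xi_i$? We answer this question when the unresolved motion is sound.

The deterministic model is the isentropic Euler system at Mach number $\e$,
\begin{equation}\label{Euler}
\p_t\rho^\e+\Div(\rho^\e u^\e)=0,\qquad
\p_tu^\e+u^\e\cdot\nabla u^\e+\e^{-2}\nabla h(\rho^\e)=0,\qquad x\in\R^3,
\end{equation}
with enthalpy $h(\rho)=(\rho^{\gamma-1}-1)/(\gamma-1)$ for $\gamma>1$, or $h=\log\rho$ for $\gamma=1$. Its particle map is denoted $X^\e_t$. Sound travels at unit speed in the \emph{fast time} $s=t/\e$.

\paragraph{Random sound.}
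Fix finitely many distinct frequencies $\nu_j>0$ and a degree $\ell$. Let $\mathcal G$ be the finite-dimensional real vector space of signals
\[
G(s,\theta)=\operatorname{Re}\sum_j g_j(\theta)e^{-i\nu_js},\qquad \theta\in S^2,
\]
where the $g_j$ are complex polynomials of degree at most $\ell$. Each signal defines a superposition of plane waves and a \emph{Stokes drift},
\begin{equation}\label{Stokes}
\psi_G(s,x)=\int_{S^2}G(s-\theta\cdot x,\theta)\,d\theta,\qquad
J[G]=\lim_{S\to\infty}\frac1S\int_0^S(\nabla\psi_G\cdot\nabla)\nabla\p_s\psi_G\,ds .
\end{equation}
Evaluating the average gives $J[G]=\sum_jJ_{\nu_j}[g_j]$, where
\begin{equation}\label{Jformula}
J_\nu[g](x)=\frac{\nu^4}{4}\iint g(\theta)\overline{g(\theta')}\,(\theta\cdot\theta')(\theta+\theta')\,
e^{i\nu(\theta-\theta')\cdot x}\,d\theta\,d\theta' .
\end{equation}
Thus $J[G]$ is divergence-free and bounded with all its derivatives. It changes sign under the involution $G^\dagger(s,\theta):=G(-s,-\theta)$.

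\begin{definition}[Admissible envelope]
A $\mathcal G$-valued process $(a_\sigma)_{\sigma\in\R}$ with smooth paths is \emph{admissible} if it is stationary, has a finite range of dependence, has the same law as $(a_{-\sigma})$, and satisfies
\[
\E\,J[a_0]=0,\qquad \E\sup_{0\le\sigma\le1}|\p_\sigma^ma_\sigma|^p<\infty\quad\hbox{for all }m,p .
\]
Its \emph{correlation fields} are any vector fields $\xi_1,\dots,\xi_K$ such that
\begin{equation}\label{GK}
\sum_{i=1}^K\xi_i(x)\otimes\xi_i(y)=\int_{-\infty}^{\infty}\E\big(J[a_0](x)\otimes J[a_\sigma](y)\big)\,d\sigma .
\end{equation}
\end{definition}

Such fields exist, since the right side is a nonnegative symmetric tensor over the finite-dimensional span of the $J[G]$. Gaussian examples are given in Section \ref{examples-sec}.

Fix an exponent $\frac13<\beta<\frac12$ and a cutoff $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. The sound has amplitude $\delta$ and coherence time $\tau$, where
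\begin{equation}\label{scales}
\delta=\e^\beta,\qquad \tau=\e\,\delta^{-4}.
\end{equation}
Its displacement potential is the following solution of the linear wave equation:
\begin{equation}\label{sound}
\psi(s,x)=\delta\int_{S^2}H(s-\theta\cdot x,\theta)\,d\theta,\qquad
H(s,\theta)=\chi(\e^2s)\,a_{s/\tau}(s,\theta).
\end{equation}
The cutoff makes the energy finite. The function $\psi$ enters the problem \emph{only} through the initial data for \eqref{Euler},
\begin{equation}\label{data}
h(\rho^\e)\big|_{t=0}=-\p_s^2\psi(0,\cdot),\qquad
u^\e\big|_{t=0}=u_0+\e^{-1}\nabla\p_s\psi(0,\cdot).
\end{equation}

\paragraph{Main results.}
Let $P$ be the Leray projection and $B_R$ the ball of radius $R$ about the origin.

\begin{definition}[Convergence]\label{conv-def}
A sequence of solutions of \eqref{Euler}, with $\e=\e_n\to0$, \emph{converges to} $\omega$ if the following holds for every $T<T^*$. For all large $n$ the solution is smooth on $[0,T]$, and for all $m$ and $R$, uniformly in $t\le T$,
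\begin{gather}
\|\curl u^\e-\omega\|_{H^m}+\|Pu^\e-u\|_{H^m}+\|\rho^\e-1\|_{C^m}\to0,\label{conv1}\\
\|X^\e_t-X_t\|_{C^m(B_R)}\to0,\qquad \Big\|\int_0^t(u^\e-u)\,dt'\Big\|_{C^m(B_R)}\to0.\label{conv2}
\end{gather}
\end{definition}

\begin{theorem}[Derivation of the stochastic Euler equations]\label{main-thm}
Let $a$ be an admissible envelope with correlation fields $\xi_i$, and let $\e_n\to0$. One may realise a copy of $a$ for each $n$, together with Brownian motions $W_i$, on a single probability space so that the following holds almost surely. For every divergence-free $\omega_0\in C_c^\infty(\R^3)$, the solutions of the deterministic system \eqref{Euler} with data \eqref{data} converge to the solution of \eqref{SALT}.
\end{theorem}

This is convergence in law, stated through a coupling because the lifespan $T^*$ is random. No smallness is required of $\omega_0$, of the $\xi_i$, or of $T$.

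\begin{theorem}[Every choice of noise arises]\label{all-thm}
Let $\xi_1,\dots,\xi_K\in C_b^\infty(\R^3)$ and $\omega_0\in C_c^\infty(\R^3)$ be divergence-free. There are admissible envelopes $a^n$, with values in spaces $\mathcal G_n$, Mach numbers $\e_n\to0$, and a coupling under which the solutions of \eqref{Euler}, \eqref{data} almost surely converge to the solution of \eqref{SALT} with these $\xi_i$.
\end{theorem}

\paragraph{Interpretation in terms of circulation.}
The gas satisfies Kelvin's theorem exactly, and gradients do not contribute to loop integrals. Hence, for every smooth loop $c$,
\[
\oint_cu_0\cdot dx=\oint_{X^\e_t(c)}u^\e\cdot dx=\oint_{X^\e_t(c)}Pu^\e\cdot dx
\;\longrightarrow\;\oint_{X_t(c)}u\cdot dx .
\]
This is the stochastic Kelvin theorem of \cite{Holm}. The sound moves the loop but drops out of the integrand, which explains why the noise must stretch vortex lines as well as transport them. By \eqref{conv2}, $u$ is the Eulerian mean velocity of the gas and $dx_t$ is its Lagrangian mean displacement. Likewise, the conserved helicity $\int u^\e\cdot\curl u^\e=\int Pu^\e\cdot\curl u^\e$ converges to the conserved helicity of \eqref{SALT}.

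\begin{remark}[Earlier derivations of transport noise]
Cotter, Gottwald and Holm \cite{CGH} proposed obtaining the stochastic particle paths by homogenisation. Diamantakis, Hu and Leahy \cite{DHL} proved such a limit for a flow map assumed to factor into a slow map and a prescribed chaotic one, and closed the slow dynamics by a variational principle. Flandoli and Pappalettera \cite{FP} and Debussche and Pappalettera \cite{DP} obtained transport noise from two-scale systems whose fast component is damped and stochastically forced. Debussche, Hug and M\'emin \cite{DHM} recently treated advection by a prescribed fast Markov field, which is not required to satisfy a momentum balance. In these works the fast motion, or the force driving it, is supplied from outside. Here both scales belong to a single solution of \eqref{Euler}. We know of no earlier derivation of the three-dimensional equations \eqref{SALT} from an unforced deterministic fluid equation.
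\end{remark}

\begin{remark}[Sources of the mechanism and of the tools]
That waves transport vorticity by their Stokes drift is the content of the Craik--Leibovich and generalised Lagrangian mean theories \cite{CL,AM}. A formal acoustic version is due to Vladimirov and Ilin \cite{VI}. That a fluctuating Stokes drift disperses particles is known from \cite{HH,BHC}.

In the classical incompressible limit \cite{KM,Ukai}, the velocity of the sound is bounded and leaves no trace. The lifespan theorems \cite{Sideris,HY} concern localised sound, which disperses. In our regime sound keeps arriving, its energy diverges, and $\int_0^T\|\nabla u^\e\|_\infty dt$ grows like $\e^{\beta-1}$, so the standard energy estimate gives no uniform existence time. We use the local energy method of \cite{KSS,Sterbenz,MS}, and couple it to a vorticity estimate in a moving frame. The probabilistic step follows \cite{KellyM,DHL}.
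\end{remark}

\paragraph{Plan of the paper.}
Section \ref{frame-sec} writes \eqref{SALT} in a moving frame and proves a stability lemma. Section \ref{sound-sec} gives two estimates for the wave equation and constructs the frame that follows the sound. Section \ref{red-sec} proves a deterministic reduction theorem, which is the main step. Section \ref{noise-sec} proves Theorem \ref{main-thm}. Section \ref{examples-sec} treats examples and proves Theorem \ref{all-thm}. Section \ref{concl-sec} discusses the scope of the results.

\section{Vorticity dynamics in a moving frame}\label{frame-sec}

A \emph{frame} is a family $\Theta_t$ of smooth diffeomorphisms of $\R^3$ which is continuous in $t$ in every $C^m(B_R)$. Frames \emph{converge} if they do so in all these norms, uniformly on bounded time intervals. For a closed, compactly supported 2-form $\varpi$, define the vector field
\[
\mathcal K_\Theta\varpi=\Theta^*\big(\curl(-\Delta)^{-1}\Theta_*\varpi\big).
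\]
If $\supp\varpi\subset\overline B_R$, then elliptic regularity gives
\begin{equation}\label{BS}
\|\mathcal K_\Theta\varpi\|_{H^{m+1}(B_R)}\lesssim\|\varpi\|_{H^m},\qquad m\ge0,
\end{equation}
uniformly along a convergent sequence of frames. Suppose that $\p_t\varpi+\pounds_w\varpi=0$ and $\p_t\varpi'+\pounds_{w'}\varpi'=0$, with both forms supported in $\overline B_R$. The usual energy and commutator estimates \cite{Majda} give
\begin{align}
\tfrac{d}{dt}\|\varpi\|_{H^m}&\lesssim\|w\|_{C^1(B_R)}\|\varpi\|_{H^m}+\|w\|_{H^{m+1}(B_R)}\|\varpi\|_{L^\infty},\label{tame}\\
\tfrac{d}{dt}\|\varpi'-\varpi\|_{L^2}&\lesssim\|w'\|_{C^1(B_R)}\|\varpi'-\varpi\|_{L^2}+\|w'-w\|_{H^1(B_R)}\|\varpi\|_{C^1}.\label{diff}
\end{align}

Given a frame $\Phi$ with $\Phi_0=\mathrm{Id}$, consider
\begin{equation}\label{pulled}
\p_t\varpi+\pounds_w\varpi=0,\qquad w=\mathcal K_{\Phi_t}\varpi,\qquad\varpi(0)=\omega_0 .
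\end{equation}
By \eqref{BS} and \eqref{tame}, the Picard iterates have bounded support and are bounded in $H^2$ on a short time interval, and then in every $H^m$ on the same interval. By \eqref{diff} they converge, and solutions are unique. So \eqref{pulled} has a unique maximal smooth, compactly supported solution on an interval $[0,T^*)$. It continues as long as its support and its $H^2$ norm stay bounded. Let $\Psi_t$ be the flow of $w$, and put
\begin{equation}\label{pushed}
\omega=\Phi_{t*}\varpi,\qquad u=\curl(-\Delta)^{-1}\omega,\qquad X_t=\Phi_t\circ\Psi_t .
\end{equation}
When $\Phi$ is the stochastic flow of $\sum_i\xi_i\circ dW_i$, the iterates are adapted. The Kunita--It\^o--Wentzell formula \cite{KIW} then shows that \eqref{pulled} is equivalent to \eqref{SALT}, and that $X_t$ is the flow of $dx_t$; see also \cite{DHL}. Through \eqref{pushed}, Definition \ref{conv-def} makes sense for any frame $\Phi$.

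Fix $T<T^*$, and choose $R_0,R,M$ such that
\begin{equation}\label{RM}
\supp\omega_0\subset B_{R_0-1},\qquad \Psi_t(B_{R_0})\subset B_{R-1}\ \hbox{ for }t\le T,\qquad M=1+\sup_{t\le T}\|\varpi\|_{H^2}.
\end{equation}

\begin{lemma}[Stability]\label{stab-lem}
Let $k\ge4$, and let frames $\Theta^n$ converge to $\Phi$ on $[0,T]$. Let $\varpi^n$ be smooth solutions on $[0,T_n]\subset[0,T]$ of
\begin{equation}\label{perturbed}
\p_t\varpi^n+\pounds_{w^n}\varpi^n=0,\qquad w^n=\mathcal K_{\Theta^n}\varpi^n+f^n,\qquad\varpi^n(0)=(\Theta^n_0)^*\omega_0 .
\end{equation}
Assume that $\supp\varpi^n\subset\overline B_R$, $\|\varpi^n\|_{H^2}\le M$, and $\sup_t\|f^n\|_{C^{k+1}(B_R)}\to0$. Then, uniformly on $[0,T_n]$, the forms $\varpi^n$ are bounded in $H^k$, $\varpi^n-\varpi\to0$ in $H^{k-1}$, and the flows of $w^n$ satisfy $\Psi^n-\Psi\to0$ in $C^{k-3}(B_{R_0})$. In particular, $\supp\varpi^n\subset B_{R-1/2}$ and $\|\varpi^n\|_{H^2}\le M-\frac12$ for large $n$.
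\end{lemma}

\begin{proof}
By \eqref{BS}, $w^n$ is bounded in $C^1(B_R)$, so \eqref{tame} bounds $\varpi^n$ in $H^k$. Write
\[
w^n-w=\mathcal K_{\Theta^n}(\varpi^n-\varpi)+(\mathcal K_{\Theta^n}-\mathcal K_\Phi)\varpi+f^n .
\]
The last two terms tend to zero in $H^{k+1}(B_R)$, since $\varpi$ is smooth. Hence \eqref{BS}, \eqref{diff} and Gronwall's inequality give convergence in $L^2$, and interpolation gives it in $H^{k-1}$. Then $w^n-w\to0$ in $H^k(B_R)\subset C^{k-2}(B_R)$, so the flows converge. The support of $\varpi^n$ is carried by $\Psi^n$.
\end{proof}

\section{Sound waves and their Lagrangian mean frame}\label{sound-sec}

We work in fast time, on an interval $[0,S]$ with $S\le L:=T/\e$, and put $\Lambda=\log L$. Write $\p=(\p_s,\nabla)$, $r=|x|$, $\jb x=(1+r^2)^{1/2}$ and $\Box=\p_s^2-\Delta$. Let $\Box^{-1}$ be the solution operator with zero Cauchy data at $s=0$. The symbol $\Gamma^\alpha$ denotes any product of $|\alpha|$ of the vector fields $\p_i$ and $x_i\p_j-x_j\p_i$. These commute with $\Box$, and their commutators with $\nabla$ are constant combinations of the components of $\nabla$. Set
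\[
[f]_{m,p}=\max_{|\alpha|\le m}\ \sup_{[0,S]\times\R^3}\jb x^p|\Gamma^\alpha f|,\qquad
\tn f=\sup_{s\le S}\|f\|_{L^2}+\|\jb x^{-1/2}f\|_{L^2([0,S]\times\R^3)} .
\]
Implicit constants never depend on $\e$ or $S$, and $\e$ is always taken small enough.

\subsection{Two estimates for the wave equation}

For a function $f$ on $S^2$, let $\mathcal A_\mu f$ be its average over the circle $\theta\cdot x/r=\mu$. Then $\p_\mu((1-\mu^2)\p_\mu\mathcal A_\mu f)=\mathcal A_\mu\Delta_\theta f$. Integrating from the nearer of $\mu=\pm1$ gives
\begin{equation}\label{circle}
|\p_\mu\mathcal A_\mu f|\le\sup|\Delta_\theta f| .
\end{equation}
Recall that $\Delta_\theta$ is the sum of the squares of the rotation fields.

\begin{lemma}[Pointwise estimate]\label{point-lem}
For every $m$, $\ [\p\,\Box^{-1}F]_{m,1}\lesssim\Lambda\,[F]_{m+2,2}$.
\end{lemma}

\begin{proof}
By commutation we may take $m=0$. Kirchhoff's formula is $\Box^{-1}F(s)=\int_0^s\mathcal R_{s-s'}F(s')\,ds'$, where $\mathcal R_\sigma f(x)$ is $\sigma$ times the mean of $f$ over $|y-x|=\sigma$. Parametrising this sphere by $\lambda=|y|$ gives
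\[
\mathcal R_\sigma f(x)=\frac1{2r}\int_{|r-\sigma|}^{r+\sigma}\lambda\,\mathcal A_\mu[f(\lambda\,\cdot)]\,d\lambda,\qquad
\mu=\frac{r^2+\lambda^2-\sigma^2}{2r\lambda},\qquad|\p_\sigma\mu|,\,|\p_r\mu|\le\frac{\sigma}{r\lambda}.
\]
Suppose $|\Gamma^\alpha f|\le\jb x^{-2}$ for $|\alpha|\le2$. It suffices to prove
\begin{equation}\label{kernel}
|\nabla_{\sigma,x}\mathcal R_\sigma f(x)|\lesssim\jb r^{-1}\jb{r-\sigma}^{-1}
\end{equation}
and integrate over $0\le\sigma\le L$. For $r\le1$, differentiating the spherical mean directly gives the bound $(1+\sigma)\jb\sigma^{-2}$. For $r\ge1$ there are three kinds of terms. Derivatives of the endpoints satisfy \eqref{kernel} immediately. By \eqref{circle}, derivatives of $\mu$ contribute at most a constant times
\[
\frac\sigma{r^2}\int_{|r-\sigma|}^{r+\sigma}\jb\lambda^{-2}d\lambda\lesssim\frac{\sigma\min(r,\sigma)}{r^2\jb{r-\sigma}\jb{r+\sigma}}\le\frac1{r\jb{r-\sigma}} .
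\]
Finally, angular derivatives are $r^{-1}$ times rotation fields, which commute with $\mathcal R_\sigma$. These and the derivative of the factor $1/r$ contribute at most a constant times $r^{-2}\int_{|r-\sigma|}^{r+\sigma}\jb\lambda^{-1}d\lambda\le2r^{-1}\jb{r-\sigma}^{-1}$.
\end{proof}

The next estimate is a version of one in \cite{MS}, and uses the multiplier of \cite{Sterbenz}. Put $r_L=\min(\jb x,L)$.

\begin{lemma}[Local energy estimate]\label{LE-lem}
Let $\mathcal P=\Box+g^{ab}\p_a\p_b$, with $g$ symmetric and $|g|+|\p g|\lesssim\eta\jb x^{-1}$ on $[0,S]\times\R^3$. If $\eta\Lambda$ is small enough, then for smooth $f$ with square-integrable derivatives of all orders,
\[
\tn{\p f}\lesssim\Lambda\big(\|\p f(0)\|_{L^2}+\|r_L^{1/2}\mathcal Pf\|_{L^2([0,S]\times\R^3)}\big).
\]
\end{lemma}

\begin{proof}
Let $E_0$ and $F$ be the two norms on the right. Put $E=\sup_s\|\p f\|_{L^2}$ and $Q=\|r_L^{-1/2}(|\p f|+|f|/\jb x)\|_{L^2_{s,x}}$. Multiplying by $\p_sf$ gives $E^2\lesssim E_0^2+FQ+\eta Q^2$.

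For $\lambda\ge1$, put $\mathcal Mf=(r\p_rf+f)/(r+\lambda)$. Let $\nabla_{\rm ang}$ be the angular part of the gradient. Integration by parts gives
\[
\int\Box f\,\mathcal Mf\,dx=\frac d{ds}\int f_s\,\mathcal Mf\,dx
+\int\Big(\frac{\lambda(f_s^2+f_r^2)+(2r+\lambda)|\nabla_{\rm ang}f|^2}{2(r+\lambda)^2}+\frac{\lambda f^2}{r(r+\lambda)^3}\Big)dx .
\]
Uniformly in $\lambda$, the field $x/(r+\lambda)$ is bounded with gradient $O(\jb x^{-1})$, and $1/(r+\lambda)=O(\jb x^{-1})$ has gradient $O(\jb x^{-2})$. So integrating $g^{ab}\p_a\p_bf\,\mathcal Mf$ by parts leaves endpoint terms in time and an error bounded by $C\eta\jb x^{-1}|\p f|(|\p f|+|f|/\jb x)$. By Hardy's inequality all endpoint terms are $O(E^2)$. The time integral of the positive term above is therefore $O(E^2+FQ+\eta Q^2)$.

Summing over dyadic $\lambda\le L$ controls the part of $Q^2$ where $r\le L$. The remaining part is $O(E^2)$, by Hardy's inequality and $S\le L$. Thus $E^2+Q^2\lesssim\Lambda(E_0^2+FQ+\eta Q^2)$, which proves the lemma.
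\end{proof}

\subsection{The frame that follows the sound}

Until the end of Section \ref{red-sec} we allow $\frac13<\beta\le\frac12$, so that
\begin{equation}\label{order}
\delta^3\ll\e\le\delta^2,\qquad\tau^{-1}\le\delta .
\end{equation}
The envelopes $a=a^\e$ are now deterministic smooth $\mathcal G$-valued functions satisfying
\begin{equation}\label{subpoly}
\sup_{|\sigma|\le\e^{-2}}|\p_\sigma^ma^\e_\sigma|=O(\e^{-\kappa})\qquad\hbox{for all }m\ge0,\ \kappa>0 .
\end{equation}
Define a second-order correction to $\psi$ by
\begin{equation}\label{psi2}
q=\tfrac12|\nabla\psi_s|^2+\tfrac{\gamma-1}2\psi_{ss}^2,\qquad
\psi_2=\Box^{-1}\big(-\tfrac12|\nabla\psi_s|^2-q+q|_{s=0}\big).
\end{equation}

\begin{lemma}\label{sound-lem}
For all $m$, $\alpha$ and $\kappa>0$,
\[
[\p\psi]_{m,1}\lesssim\delta^{1-\kappa},\qquad[\p\psi_2]_{m,1}\lesssim\delta^{2-\kappa},\qquad\|\Gamma^\alpha\p\psi(0)\|_{L^2}\lesssim\e^{-1}.
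\]
\end{lemma}

\begin{proof}
In \eqref{sound}, $\p_i$ acts as $-\theta_i\p_s$, and rotations in $x$ become rotations in $\theta$. So $\Gamma^\alpha\p\psi=\delta\int(\p_s\widetilde H)(s-\theta\cdot x,\theta)\,d\theta$, where $\widetilde H$ is supported in $|s|\le2\e^{-2}$ and is $O(\delta^{-\kappa})$ with its derivatives. Integrate by parts in $\mu=\theta\cdot x/r$:
\[
\Gamma^\alpha\p\psi=\frac{2\pi\delta}r\Big(-\big[(\mathcal A_\mu\widetilde H)(s-r\mu)\big]_{\mu=-1}^{\mu=1}+\int_{-1}^1(\p_\mu\mathcal A_\mu\widetilde H)(s-r\mu)\,d\mu\Big).
\]
With \eqref{circle}, and the trivial bound for $r\le1$, this proves the first estimate. Since $\psi_{ss}=\Delta\psi$, the second follows from Lemma \ref{point-lem}. If $s=0$ and $r>2\e^{-2}$, the endpoint terms vanish and the integrand is supported in $|\mu|\le2\e^{-2}/r$. This gives the bound $\delta^{1-\kappa}\e^{-2}r^{-2}$ there, and the third estimate follows.
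\end{proof}

For $G\in\mathcal G$, the oscillating part of the integrand in \eqref{Stokes} contains finitely many frequencies, all nonzero. Hence
\begin{equation}\label{Y}
(\nabla\psi_G\cdot\nabla)\nabla\p_s\psi_G=J[G]+\p_sY[G],
\end{equation}
where $Y[G](s,x)$ is quadratic in $G$ and bounded with all its derivatives. Let $\Phi^\e_t$ be the flow of the Stokes drift in slow time,
\begin{equation}\label{Phie}
\p_t\Phi^\e_t=\delta^2\e^{-1}J[a_{t/(\e\tau)}]\circ\Phi^\e_t,\qquad\Phi^\e_0=\mathrm{Id}.
\end{equation}
With $s=t/\e$, the \emph{Lagrangian mean frame} is
\begin{equation}\label{Theta}
\Theta^\e_t=(\mathrm{Id}+Z(s,\cdot))\circ\Phi^\e_t,\qquad Z=\nabla\psi+\nabla\psi_2+\delta^2Y[a_{s/\tau}](s,\cdot).
\end{equation}
By Lemma \ref{sound-lem}, $Z\to0$ in every $C^m(\R^3)$, uniformly for $s\le L$. So $\Theta^\e_t$ is a diffeomorphism for small $\e$, and $\Theta^\e$ converges to $\Phi$ whenever $\Phi^\e$ does. Let $V$ be its velocity field in fast time, defined by $\e\,\p_t\Theta^\e=V\circ\Theta^\e$.

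\begin{lemma}\label{frame-lem}
For all $m$, $R$ and $\kappa>0$, $\ \sup_{s\le L}\|V-\nabla\p_s(\psi+\psi_2)\|_{C^m(B_R)}\lesssim\delta^{3-\kappa}$.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(\delta^{3-\kappa})$ in $C^m$ on bounded sets of $y$. Fix $s\le L$ and put $G=a_{s/\tau}$. At bounded distance from the time $s$, the cutoff in \eqref{sound} equals $1$, and $H-G=O(\delta^{-\kappa}/\tau)$ with its derivatives. By \eqref{order} and \eqref{Y},
\begin{align*}
V(s,y+Z)&=\p_sZ+\delta^2(I+\nabla Z)J[G]\\
&\approx\nabla\p_s(\psi+\psi_2)+\delta^2(\p_sY[G]+J[G])
\approx\nabla\p_s(\psi+\psi_2)+(\nabla\psi\cdot\nabla)\nabla\psi_s ,
\end{align*}
with the right sides evaluated at $(s,y)$. By Taylor's formula and Lemma \ref{sound-lem}, the last expression is $\approx(\nabla\p_s(\psi+\psi_2))(s,y+Z)$. Now compose with $(\mathrm{Id}+Z)^{-1}$.
\end{proof}

\section{The deterministic reduction theorem}\label{red-sec}

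\begin{theorem}[Reduction to Lie transport by the Stokes drift]\label{red-thm}
Let $\frac13<\beta\le\frac12$ and $\e=\e_n\to0$. Suppose the envelopes satisfy \eqref{subpoly}, and the flows \eqref{Phie} converge to a frame $\Phi$. Then, for every divergence-free $\omega_0\in C_c^\infty(\R^3)$, the solutions of \eqref{Euler}, \eqref{data} converge to the solution \eqref{pushed} in the sense of Definition \ref{conv-def}.
\end{theorem}

Only continuity in time is required of $\Phi$. The proof occupies this section. It is a continuity argument in which high derivatives may be as large as $\e^{-2}$, while low derivatives are controlled almost sharply.

\subsection{Equations for the sound and for the vorticity}

Put $v(s,x)=\e u^\e(\e s,x)$, $h=h(\rho^\e(\e s,x))$, $U=(h,v)$ and $\Omega=\curl v$. With $D=\p_s+v\cdot\nabla$ and $c^2=1+(\gamma-1)h$, system \eqref{Euler} becomes
\begin{equation}\label{fast}
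Dh+c^2\Div v=0,\qquad Dv+\nabla h=0,\qquad\hbox{and hence}\qquad\p_s\Omega+\pounds_v\Omega=0 .
\end{equation}
This is a symmetrisable hyperbolic system. It has a unique local smooth solution, with every $\Gamma^\alpha U$ continuous in $L^2$, which continues while $U$ is small in $C^1$ \cite{Majda,Sideris}. The vorticity remains compactly supported. Put $\Pi=\Delta^{-1}\Div(v\times\Omega)$, and define $\phi$ by
\begin{equation}\label{Bern}
\phi_s+h=F_2:=\Pi-\tfrac12|v|^2,\qquad\phi(0)=\psi_s(0).
\end{equation}
Then $\p_s(v-\nabla\phi)=v\times\Omega-\nabla\Pi$ is divergence-free. Therefore
\begin{equation}\label{mass}
v=\nabla\phi+b,\qquad b=\curl(-\Delta)^{-1}\Omega,\qquad
h_s+\Delta\phi=F_1:=-v\cdot\nabla h-(\gamma-1)h\Div v .
\end{equation}
Both $h$ and $\phi$ satisfy wave equations for the operator
\[
\mathcal P=\p_s^2+2v\cdot\nabla\p_s+v_iv_j\p_i\p_j-c^2\Delta .
\]
To find them, apply $D$ to the first equation in \eqref{fast}, or substitute \eqref{Bern} into it. The results are
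\begin{equation}\label{waves}
\mathcal Ph=|\nabla h|^2+c^2\p_iv_j\,\p_jv_i+(\gamma-1)c^2(\Div v)^2,\qquad
\mathcal P\phi=\Pi_s+2v\cdot\nabla\Pi-v_iv_j\p_ib_j .
\end{equation}

The vorticity in the Lagrangian mean frame is $\varpi^\e(t)=\e^{-1}(\Theta^\e_t)^*\Omega(t/\e)$. It is transported in slow time by $\e^{-1}(\Theta^\e)^*(v-V)$. So it solves \eqref{perturbed}, with frame $\Theta^\e$ and
\begin{equation}\label{fe}
f^\e=\e^{-1}(\Theta^\e)^*(\nabla\phi-V).
\end{equation}

Fix $T<T^*$ and $R_0,R,M$ as in \eqref{RM}. Choose $R'$ with $\Theta^\e_t(\overline B_R)\subset B_{R'}$ for all $t\le T$ and small $\e$. Choose $\kappa>0$ with $\beta(3-11\kappa)>1$, and any integer $k\ge100/\kappa$. Put $N=2k-4$ and $\eta=\delta^{1-2\kappa}$. Our continuity hypotheses on $[0,S]$ are
\begin{equation}\label{boot}
[U]_{k,1}\le\eta,\qquad\supp\varpi^\e\subset\overline B_R,\qquad\|\varpi^\e\|_{H^2}\le M,\qquad
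\|\varpi^\e\|_{H^k}\le\delta^{-\kappa},\qquad\|f^\e\|_{C^1(B_R)}\le1 .
\end{equation}
By Lemmas \ref{sound-lem} and \ref{frame-lem}, and since $\p_s\psi_2(0)=0$, they hold strictly at $S=0$. Under them, $\supp\Omega\subset B_{R'}$ and $\|\Omega\|_{H^m}\lesssim\e\|\varpi^\e\|_{H^m}$ for every $m$.

If $g$ is supported in $B_{R'}$, then outside $B_{2R'}$ every $\Gamma^\alpha\nabla\Delta^{-1}g$ is $O(r^{-2}\|g\|_{L^1})$. Together with local elliptic estimates, this gives, for $|\alpha|\le m+1$,
\begin{equation}\label{pot}
[\nabla\Delta^{-1}g]_{m,2}\lesssim\|g\|_{C^m},\qquad
\|\Gamma^\alpha\nabla\Delta^{-1}g\|_{L^2}+\Lambda^{-1/2}\|r_L^{1/2}\Gamma^\alpha\nabla\Delta^{-1}g\|_{L^2}\lesssim\|g\|_{H^m}.
\end{equation}

\subsection{High derivatives}

Define
\[
\|f\|_\sharp=\sum_{|\alpha|\le N}\big(\tn{\Gamma^\alpha f}+\tn{\nabla\Gamma^\alpha f}\big),\qquad A=\|U\|_\sharp,\qquad
A_0=\sum_{|\alpha|\le N}\big(\tn{\p\Gamma^\alpha\phi}+\tn{\p\Gamma^\alpha h}\big).
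\]

\begin{lemma}\label{high-lem}
Under \eqref{boot}, $\ A+\sup_t\|\varpi^\e\|_{H^N}\lesssim\e^{-2}$.
\end{lemma}

It is essential that the exponent does not depend on $N$.

\begin{proof}
\emph{The sound.} By \eqref{pot}, \eqref{Bern} and \eqref{mass},
\begin{equation}\label{aux}
[(b,\Pi,\p\phi)]_{k-1,1}\lesssim\eta,\qquad\|(b,\p\phi)\|_\sharp\lesssim A,\qquad\|\Pi\|_\sharp\lesssim\eta A .
\end{equation}
Write $\mathcal P=\Box+g^{ab}\p_a\p_b$. Here $g^{00}=0$, and $g$ is a polynomial in $U$ with no constant term. By \eqref{fast}, $\p_sU$ is a polynomial in $U$ and $\nabla U$. So Lemma \ref{LE-lem} applies.

Let $f$ be $h$ or $\phi$, and let $|\alpha|\le N$. The commutator $[\mathcal P,\Gamma^\alpha]f$ is a sum of terms $(\Gamma^{\alpha'}g)\,\nabla\p\Gamma^{\alpha''}f$, with $|\alpha'|+|\alpha''|\le N$ and $|\alpha''|\le N-1$. Consider these terms together with those obtained by applying $\Gamma^\alpha$ to the right sides of \eqref{waves}, other than $\Gamma^\alpha\Pi_s$. Each is a product of at least two factors, and all but one of the factors receive at most $N/2=k-2$ of the fields $\Gamma$. By \eqref{boot} and \eqref{aux}, those factors are $O(\eta\jb x^{-1})$, while the remaining factor is $O(A)$ in the norm $\tn\cdot$. Since $r_L^{1/2}\jb x^{-1}\le\jb x^{-1/2}$, each product, multiplied by $r_L^{1/2}$, is $O(\eta A)$ in $L^2_{s,x}$.

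For the term $\Gamma^\alpha\Pi_s$, use $\p_s(v\times\Omega)=v_s\times\Omega+v\times\curl(v\times\Omega)$ and \eqref{pot}:
\[
\|r_L^{1/2}\Gamma^\alpha\Pi_s\|_{L^2_x}\lesssim\Lambda^{1/2}\|\p_s(v\times\Omega)\|_{H^{N-1}}\lesssim\Lambda^{1/2}\eta\,\|U\|_{H^{N+1}(B_{R'})}.
\]
The last norm is $O(A)$ in $L^2_s$. The initial energies are $O(\e^{-1})$ by Lemma \ref{sound-lem}. Thus Lemma \ref{LE-lem} gives
\begin{equation}\label{A0}
A_0\lesssim\Lambda\e^{-1}+\Lambda^2\eta A .
\end{equation}

We next recover $h$ from $h=F_2-\phi_s$, and the second derivatives of $\phi$ from
\[
\nabla^2\Gamma^\alpha\phi=\nabla^2\Delta^{-1}\Gamma^\alpha(F_1-h_s).
\]
The operator $\nabla^2\Delta^{-1}$ is bounded on $L^2$ and on $L^2(\jb x^{-1}dx)$, because $\jb x^{-1}$ is an $A_2$ weight \cite[Ch.~V]{Stein}. Also $\tn{\Gamma^\alpha F_1}+\tn{\Gamma^\alpha F_2}\lesssim\eta A$ for $|\alpha|\le N$. Hence
\begin{equation}\label{A1}
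A_1:=\|(h,\nabla\phi)\|_\sharp\lesssim A_0+\eta A .
\end{equation}

\emph{The vorticity.} By \eqref{BS}, \eqref{tame} and \eqref{boot}, in slow time,
\[
\tfrac d{dt}\|\varpi^\e\|_{H^N}\lesssim\|\varpi^\e\|_{H^N}+\|f^\e\|_{H^{N+1}(B_R)} .
\]
The field $V$ is bounded in $C^{N+1}(B_{R'})$. So \eqref{fe} and the Cauchy--Schwarz inequality give
\begin{equation}\label{highvort}
\sup_t\|\varpi^\e\|_{H^N}\lesssim1+\int_0^S\big(1+\|\nabla\phi\|_{H^{N+1}(B_{R'})}\big)\,ds\lesssim\e^{-1}+\e^{-1/2}A_1 .
\end{equation}
By \eqref{pot},
\[
\|b\|_\sharp\lesssim L^{1/2}\sup_s\|\Omega\|_{H^N}\lesssim\e^{1/2}\sup_t\|\varpi^\e\|_{H^N}\lesssim\e^{-1/2}+A_1 .
\]
The powers of $\e$ multiplying $A_1$ have cancelled. Combining this with \eqref{A0} and \eqref{A1} yields $A\lesssim\Lambda\e^{-1}+\Lambda^2\eta A$. Since $\Lambda^2\eta\to0$, we obtain $A\lesssim\Lambda\e^{-1}$, and \eqref{highvort} finishes the proof.
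\end{proof}

\subsection{Low derivatives}

\begin{lemma}\label{low-lem}
Let $U^0=(-\psi_{ss},\nabla\psi_s)$. Under \eqref{boot},
\[
[U-U^0]_{k+6,1}\lesssim\delta^{2-7\kappa},\qquad[\nabla\phi-\nabla\p_s(\psi+\psi_2)]_{k+2,1}\lesssim\delta^{3-11\kappa}.
\]
\end{lemma}

\begin{proof}
Sobolev embedding on spheres and in the radial variable gives $\sup\jb x|f|\lesssim\sum_{|\alpha|\le3}\|\Gamma^\alpha f\|_{L^2}$. By Lemma \ref{high-lem}, $[U]_{N-3,1}\lesssim\e^{-2}\le\delta^{-6}$. The flow of each $\Gamma$ changes $\jb x$ by a bounded factor in unit time. So Landau's inequality along its orbits gives $[U]_{j+1,1}^2\lesssim[U]_{j,1}[U]_{j+2,1}$.

We may therefore interpolate $U$ between the orders $k$ and $N-3$, with weight $10/(k-7)\le\kappa/7$ on the high norm. Likewise we interpolate $\varpi^\e$ between $H^k$ and $H^N$, with weight $12/(k-4)\le\kappa/7$. This gives
\[
[U]_{k+10,1}\lesssim\delta^{1-3\kappa},\qquad\|\varpi^\e\|_{H^{k+12}}\lesssim\delta^{-2\kappa}.
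\]
From \eqref{pot} and $\e\le\delta^2$, it follows that
\begin{equation}\label{small}
[b]_{k+10,2}\lesssim\delta^{2-2\kappa},\qquad[\Pi]_{k+10,2}\lesssim\delta^{3-5\kappa},\qquad[F_1]_{k+9,2}+[F_2]_{k+9,2}\lesssim\delta^{2-6\kappa}.
\end{equation}

By \eqref{Bern} and \eqref{mass}, $\Box\phi=\p_sF_2-F_1$, with Cauchy data $(\psi_s,\psi_{ss}+F_2)$ at $s=0$. Hence
\begin{equation}\label{Duhamel}
\phi=\psi_s+\p_s\Box^{-1}F_2-\Box^{-1}F_1,\qquad h=-\psi_{ss}-\Div\Box^{-1}\nabla F_2+\p_s\Box^{-1}F_1 .
\end{equation}
Lemma \ref{point-lem} and \eqref{small} now give the first assertion.

If $U$ is replaced by $U^0$ in the definition of $F_1$, the result is exactly $\p_sq$, because $\Delta\psi=\psi_{ss}$. So the first assertion and \eqref{small} imply
\[
[F_1-\p_sq]_{k+5,2}+\big[F_2+\tfrac12|\nabla\psi_s|^2\big]_{k+5,2}\lesssim\delta^{3-10\kappa}.
\]
Moreover, $\Box^{-1}\p_sq=\p_s\Box^{-1}(q-q|_{s=0})$. Thus \eqref{psi2} and \eqref{Duhamel} give
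\[
\phi-\p_s(\psi+\psi_2)=\p_s\Box^{-1}\big(F_2+\tfrac12|\nabla\psi_s|^2\big)-\Box^{-1}(F_1-\p_sq).
\]
Taking the gradient and applying Lemma \ref{point-lem} proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red-thm}]
Under \eqref{boot}, Lemmas \ref{sound-lem}, \ref{frame-lem} and \ref{low-lem} give, uniformly in $S\le L$,
\[
[U]_{k,1}\lesssim\delta^{1-\kappa}\ll\eta,\qquad\|f^\e\|_{C^{k+1}(B_R)}\lesssim\e^{-1}\delta^{3-11\kappa}\to0 .
\]
Lemma \ref{stab-lem} then strictly improves the other three hypotheses in \eqref{boot}. By continuity, for small $\e$ the solution exists and satisfies \eqref{boot} on all of $[0,L]$.

Now $\curl u^\e=\Theta^\e_*\varpi^\e$, $Pu^\e=b/\e$, and $X^\e_t=\Theta^\e_t\circ\Psi^\e_t\circ(\Theta^\e_0)^{-1}$, where $\Psi^\e$ is the flow that transports $\varpi^\e$. Since $k$ and $R_0$ may be taken arbitrarily large, Lemma \ref{stab-lem} and the bound on $U$ prove \eqref{conv1} and the first limit in \eqref{conv2}. Finally, by Lemma \ref{low-lem},
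\[
\int_0^t(u^\e-Pu^\e)\,dt'=\int_0^{t/\e}\nabla\phi\,ds=\nabla(\psi+\psi_2)\Big|_0^{t/\e}+O(\e^{-1}\delta^{3-11\kappa})\to0
\]
in $C^k$, which proves the second.
\end{proof}

\section{From Stokes drift to Stratonovich noise}\label{noise-sec}

We use two facts from rough path theory \cite{FV,FH}, with a fixed H\"older exponent in $(\frac13,\frac12)$.

First, consider geometric rough paths whose increments and iterated integrals over intervals of length $l$ are uniformly $O(l^{1/2})$ and $O(l)$ in every $L^p$. Their laws are tight in the H\"older rough path topology.

Second, for vector fields in $C_b^\infty$, the flow of the rough differential equation depends continuously on the driving path and on the vector fields, in the sense of convergence of frames. It is the ordinary flow for a smooth path, and the Stratonovich flow for the Stratonovich lift of Brownian motion.

Let $a$ be admissible. Choose a basis $\Xi_1,\dots,\Xi_d$ of the span of the $J[G]$, and write $J[a_\sigma]=\sum_lj^l_\sigma\,\Xi_l$. Put
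\[
z_\sigma=\int_0^\sigma j_{\sigma'}\,d\sigma',\qquad\mathbf z_\sigma=\int_0^\sigma z_{\sigma'}\otimes j_{\sigma'}\,d\sigma',\qquad
\Sigma=\int_\R\E(j_0\otimes j_\sigma)\,d\sigma .
\]

\begin{lemma}[Invariance principle]\label{wip-lem}
As $\lambda\to0$, the pair $(\lambda^{1/2}z_{t/\lambda},\lambda\mathbf z_{t/\lambda})$ converges in law, as a H\"older rough path on bounded intervals, to the Stratonovich lift of a Brownian motion $B$ with covariance $\Sigma$.
\end{lemma}

\begin{proof}
We use the standard martingale decomposition; compare \cite{KellyM}. Let $\mathcal F_n$ be generated by $(a_\sigma)_{\sigma\le n}$. Let $y_n$ and $\mathbf y_n$ be the integral and the iterated integral of $j$ over $[n,n+1]$. Put
\[
e_n=\int_n^\infty\E(j_\sigma\,|\,\mathcal F_n)\,d\sigma,\qquad D_n=y_n+e_{n+1}-e_n .
\]
The integrand vanishes beyond the range of dependence, since $\E j=0$. The $D_n$ are stationary, ergodic martingale differences with all moments. Summation by parts gives
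\[
z_n=\sum_{i<n}D_i+e_0-e_n,\qquad
\mathbf z_n=\sum_{i<n}z_i\otimes D_i+\sum_{i<n}(\mathbf y_i+y_i\otimes e_{i+1})-z_n\otimes e_n .
\]
The first identity shows that $\E(D_0\otimes D_0)=\Sigma$. Burkholder's inequality gives $\|z_\sigma\|_{L^p}\lesssim\sigma^{1/2}$ and $\|\mathbf z_\sigma\|_{L^p}\lesssim\sigma$; for $\sigma\le1$ these bounds are immediate. With stationarity, they imply tightness.

By the martingale invariance principle and \cite[Theorem 2.2]{KP}, the rescaled $z_n$ and $\sum z_i\otimes D_i$ converge jointly to $B$ and the It\^o integral $\int B\otimes dB$. The term $z_n\otimes e_n$, and the errors at non-integer times, vanish after rescaling. By the ergodic theorem, the middle sum converges to $t$ times
\[
\E(\mathbf y_0+y_0\otimes e_1)=\int_0^\infty\E(j_0\otimes j_\sigma)\,d\sigma=\tfrac12\Sigma,
\]
where we have used reversibility. This is the Stratonovich correction.
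\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Put $\lambda=\e\tau=\e^{2-4\beta}$, which tends to zero. By \eqref{scales}, $\delta^2\tau=\lambda^{1/2}$. So \eqref{Phie} is the equation with vector fields $\Xi_l$ driven by the path $\lambda^{1/2}z_{t/\lambda}$.

Let $M^\e_m$ be the supremum of the derivatives of $a$ of order at most $m$ over $|\sigma|\le\e^{-2}$. By stationarity and Markov's inequality, $\mathbb P(M^\e_m>\e^{-\kappa})\lesssim\e^{p\kappa-2}$ for all $p$. Hence $(\e^{1/m}M^\e_m)_{m\ge1}\to0$ in probability in $\R^{\mathbb N}$.

Apply Skorokhod's theorem to this sequence jointly with the rough paths of Lemma \ref{wip-lem}, and attach the envelopes by their regular conditional laws. After enlarging the space, \eqref{GK} allows us to write $\sum_l\Xi_lB^l=\sum_i\xi_iW_i$. Almost surely, \eqref{subpoly} holds and $\Phi^\e$ converges to the stochastic flow of $\sum_i\xi_i\circ dW_i$. This event does not involve $\omega_0$, and Theorem \ref{red-thm} applies on it.
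\end{proof}

\section{Examples}\label{examples-sec}

\subsection{Gaussian sound}

A basis of $\mathcal G$ consists of the products of real spherical harmonics with $\cos\nu_js$ and $\sin\nu_js$. Let the coefficients of $a$ in this basis be independent, centred, stationary Gaussian processes with smooth, compactly supported covariances. The involution $G\mapsto G^\dagger$ only changes the signs of some coefficients, so it preserves the law of $a$. It also reverses $J$, and therefore $\E J[a_0]=0$. The other conditions for admissibility are immediate, and Theorem \ref{main-thm} applies.

\subsection{Prescribed correlation fields}

\begin{lemma}\label{dense-lem}
Every smooth divergence-free vector field on $\R^3$ is a limit in $C^\infty_{\rm loc}$ of Stokes drifts $J[G]$, where the frequencies and the degree are allowed to vary.
\end{lemma}

\begin{proof}
Let $\zeta$ be a compactly supported vector distribution that annihilates $J_1[g]$ for all polynomials $g$. By \eqref{Jformula}, polarisation and the density of polynomials,
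\[
(\theta\cdot\theta')\,(\theta+\theta')\cdot\widehat\zeta(\theta'-\theta)=0\qquad\hbox{for all }\theta,\theta'\in S^2 .
\]
Given $0<|y|<1$, take $\theta'=n+y/2$ and $\theta=n-y/2$, with $n\perp y$ and $|n|^2=1-|y|^2/4$. Then $\theta\cdot\theta'\ne0$, so $n\cdot\widehat\zeta(y)=0$. Thus $y\times\widehat\zeta(y)=0$ near the origin, and everywhere by analyticity. Hence $\zeta$ is the gradient of a distribution, which is constant outside a ball and may be taken to vanish there. So $\zeta$ annihilates all smooth divergence-free fields. By the Hahn--Banach theorem, the span of the $J_1[g]$ is dense among them.

The set of the $J_1[g]$ is closed under multiplication by real numbers, by scaling and the involution. So every element of its span is a finite sum $\sum_jJ_1[g_j]$. This is the limit of $J[G]=\sum_jJ_{\nu_j}[g_j]$ as distinct frequencies $\nu_j$ tend to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all-thm}]
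Take a Poisson process of unit intensity on $\R$, and keep the points $\sigma_l$ that have no other point within distance $2$. These have intensity $e^{-4}$. Given signals $G_1,\dots,G_K$, attach to the points independent marks $G^{(l)}$, chosen uniformly from the list $G_1,G_1^\dagger,\dots,G_K,G_K^\dagger$. Let $\chi_0\in C_c^\infty(-1,1)$ be even, with $\int\chi_0^2=1$. Then
\[
a_\sigma=\sum_l\chi_0(\sigma-\sigma_l)\,G^{(l)}
\]
is admissible. The drifts of different marks are independent and centred, so the right side of \eqref{GK} equals $e^{-4}K^{-1}\sum_iJ[G_i](x)\otimes J[G_i](y)$. By Lemma \ref{dense-lem}, there are therefore admissible envelopes $a^n$ with correlation fields $\xi^n_i\to\xi_i$ in $C^\infty_{\rm loc}$.

Drive all the equations \eqref{SALT} by the same $W$. Let $\omega^n$ be the solution with fields $\xi^n_i$, and $T_n^*$ its lifespan. Cutting off the fields outside a large ball shows that the corresponding frames converge almost surely. Lemma \ref{stab-lem} with $f^n=0$, and a continuity argument, give $\liminf T^*_n\ge T^*$. They also give convergence of the vorticities, velocities and particle maps on every $[0,T]$ with $T<T^*$.

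For each $n$ take the coupling of Theorem \ref{main-thm}, and join these couplings so that they are conditionally independent given $W$. Choose $\e_n<1/n$ so small that the following has probability at least $1-2^{-n}$. The gas is smooth up to time $\min(n,(1-1/n)T_n^*)$, and on that interval the quantities in \eqref{conv1}--\eqref{conv2}, formed with $\omega^n$ and $m=R=n$, are at most $1/n$. The Borel--Cantelli lemma and the triangle inequality complete the proof.
\end{proof}

\subsection{Steady sound}

Take $\beta=\frac12$ and a constant envelope $a\equiv G$. Then $\Phi^\e$ is the flow of $J[G]$ for every $\e$, and Theorem \ref{red-thm} gives convergence to $\p_t\omega+\pounds_{u+J[G]}\,\omega=0$. This justifies, in free space, the acoustic Craik--Leibovich equation obtained formally in \cite{VI}.

\section{Conclusions}\label{concl-sec}

The stochastic Euler equations of \cite{Holm} describe the vortical motion of a deterministic ideal gas at low Mach number in a random sound field. In this regime the features postulated in the variational approach become theorems. The noise acts by Lie transport because the gas conserves circulation. It is Stratonovich because the particle paths are driven by a smooth, statistically reversible drift. Its correlation fields decompose the Green--Kubo covariance \eqref{GK} of the \emph{Stokes drift}. That covariance is quartic in the wave amplitude, so here the $\xi_i$ are determined by Lagrangian drift statistics, rather than by the two-point correlation of the Eulerian velocity.

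The proof uses the whole space, which lets scattered sound escape. It also uses the narrow-band condition $\beta>\frac13$, which makes cubic wave interactions negligible. Broad-band sound corresponds to $\beta=\frac14$ in \eqref{scales}, where quartic interactions may contribute an additional mean drift. That case, bounded domains, and the case in which the unresolved motion is three-dimensional turbulence are not treated here.

\begin{thebibliography}{99}\small

\bibitem{AM} D. G. Andrews and M. E. McIntyre [1978] An exact theory of nonlinear waves on a Lagrangian-mean flow, \textit{J. Fluid Mech.} 89: 609--646.

\bibitem{KIW} A. Bethencourt de L\'eon, D. D. Holm, E. Luesink and S. Takao [2020] Implications of Kunita--It\^o--Wentzell formula for $k$-forms in stochastic fluid dynamics, \textit{J. Nonlinear Sci.} 30: 1421--1454.

\bibitem{BHC} O. B\"uhler and M. Holmes-Cerfon [2009] Particle dispersion by random waves in rotating shallow water, \textit{J. Fluid Mech.} 638: 5--26.

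\bibitem{CGH} C. J. Cotter, G. A. Gottwald and D. D. Holm [2017] Stochastic partial differential fluid equations as a diffusive limit of deterministic Lagrangian multi-time dynamics, \textit{Proc. R. Soc. A} 473: 20170388.

\bibitem{CL} A. D. D. Craik and S. Leibovich [1976] A rational model for Langmuir circulations, \textit{J. Fluid Mech.} 73: 401--426.

\bibitem{CFH} D. Crisan, F. Flandoli and D. D. Holm [2019] Solution properties of a 3D stochastic Euler fluid equation, \textit{J. Nonlinear Sci.} 29: 813--870.

\bibitem{DHM} A. Debussche, B. Hug and \'E. M\'emin [2026] From random advection to transport noise and the LU framework for the Navier--Stokes equations, arXiv:2611.05050.

\bibitem{DP} A. Debussche and U. Pappalettera [2022] Second order perturbation theory of two-scale systems in fluid dynamics, arXiv:2206.07775.

\bibitem{DHL} T. Diamantakis, R. Hu and J.-M. Leahy [2024] Variational closures for composite homogenised fluid flows, arXiv:2409.10408.

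\bibitem{FP} F. Flandoli and U. Pappalettera [2021] 2D Euler equations with Stratonovich transport noise as a large-scale stochastic model reduction, \textit{J. Nonlinear Sci.} 31: 24.

\bibitem{FH} P. K. Friz and M. Hairer [2020] \textit{A Course on Rough Paths}, 2nd edition, Springer.

\bibitem{FV} P. K. Friz and N. B. Victoir [2010] \textit{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press.

\bibitem{HH} K. Herterich and K. Hasselmann [1982] The horizontal diffusion of tracers by surface waves, \textit{J. Phys. Oceanogr.} 12: 704--711.

\bibitem{Holm} D. D. Holm [2015] Variational principles for stochastic fluid dynamics, \textit{Proc. R. Soc. A} 471: 20140963.

\bibitem{HY} F. Hou and H. Yin [2021] Delayed singularity formation for the three dimensional compressible Euler equations with non-zero vorticity, arXiv:2103.03474.

\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge [2002] Almost global existence for some semilinear wave equations, \textit{J. Anal. Math.} 87: 265--279.

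\bibitem{KellyM} D. Kelly and I. Melbourne [2016] Smooth approximation of stochastic differential equations, \textit{Ann. Probab.} 44: 479--520.

\bibitem{KM} S. Klainerman and A. Majda [1981] Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, \textit{Comm. Pure Appl. Math.} 34: 481--524.

\bibitem{KP} T. G. Kurtz and P. Protter [1991] Weak limit theorems for stochastic integrals and stochastic differential equations, \textit{Ann. Probab.} 19: 1035--1070.

\bibitem{Majda} A. Majda [1984] \textit{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer.

\bibitem{MS} J. Metcalfe and C. D. Sogge [2006] Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, \textit{SIAM J. Math. Anal.} 38: 188--209.

\bibitem{Sideris} T. C. Sideris [1991] The lifespan of smooth solutions to the three-dimensional compressible Euler equations and the incompressible limit, \textit{Indiana Univ. Math. J.} 40: 535--550.

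\bibitem{Stein} E. M. Stein [1993] \textit{Harmonic Analysis}, Princeton University Press.

\bibitem{Sterbenz} J. Sterbenz [2005] Angular regularity and Strichartz estimates for the wave equation, with an appendix by I. Rodnianski, \textit{Int. Math. Res. Not.} 2005: 187--231.

\bibitem{Ukai} S. Ukai [1986] The incompressible limit and the initial layer of the compressible Euler equation, \textit{J. Math. Kyoto Univ.} 26: 323--331.

\bibitem{VI} V. A. Vladimirov and K. Ilin [2013] An asymptotic model in acoustics: acoustic drift equations, arXiv:1306.0823.

\end{thebibliography}
\end{document}
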